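# The open KPZ fixed point in the maximal current phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the space-time KPZ scaling limit of the open ASEP and of the stochastic six-vertex model on a strip, at fixed asymmetry and fixed boundary parameters in the maximal current phase. The limit is the directed landscape with paths confined to $[0,1]$. Its unique stationary law is Brownian motion plus Brownian excursion, and its growth rate is $-3/4$. We deduce that both models mix in time of order $N^{3/2}$ without cutoff, and we obtain the scaling limit on the half-line. The only exact information used about general boundary parameters is the $1/N$ correction to the stationary current.

## 1. Introduction

### 1.1 The models

Particles occupy the sites $1,\dots,N$, with occupation variables $\eta(x)\in\{0,1\}$. *Bond* $x\in\{0,\dots,N\}$ lies between sites $x$ and $x+1$. Both models are driven by independent random *gates* on the bonds.

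A bulk gate at bond $x$ carries marks $\xi^\pm\in\{0,1\}$. It changes $(\eta(x),\eta(x+1))$ from $10$ to $01$ if $\xi^+=1$, and from $01$ to $10$ if $\xi^-=1$. A boundary gate fills the adjacent site, empties it, or does nothing.

**Open ASEP.** Fix $0\le q<1$. Bulk gates arrive at rate $1+q$ on each bond. Their marks are $(1,0)$ with probability $1/(1+q)$ and $(0,1)$ otherwise. Site $1$ is filled at rate $\alpha$ and emptied at rate $\gamma$. Site $N$ is emptied at rate $\beta$ and filled at rate $\delta$. Put $v=(1-q)/2$ and $\chi=1$.

**Six-vertex model on a strip** [Y]. Fix $0<\theta_1<\theta_2<1$. There is a gate on bond $x$ at each integer time $t\equiv x \pmod 2$; the vertex $(i,j)$ of [Y] is the gate $(i-j,i+j)$. The marks $\xi^+,\xi^-$ are independent, with means $\theta_2,\theta_1$. A left boundary gate fills with probability $\mathsf a$ and empties with probability $\mathsf c$. A right boundary gate empties with probability $\mathsf b$ and fills with probability $\mathsf d$. These four numbers lie in $(0,1)$, and we assume $\mathsf a+\mathsf c\le1$ and $\mathsf b+\mathsf d<1$. Put
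$$q=\frac{\theta_1}{\theta_2},\qquad r=\frac{1-\theta_2}{1-\theta_1},\qquad v=\frac{1-\sqrt r}{1+\sqrt r},\qquad \chi=1-v^2 .$$

The *maximal current phase* of the two models is, respectively,
$$\min(\alpha-\gamma,\ \beta-\delta)>\tfrac{1-q}2,\qquad\quad \min(\mathsf a-\sqrt r\,\mathsf c,\ \mathsf b-\sqrt r\,\mathsf d)>1-\sqrt r. \tag{MC}$$

A height function satisfies $H(x)-H(x-1)=1-2\eta(x)$. The value $H(x)$ changes by $+2$ or $-2$ when a particle crosses bond $x$ to the right or to the left. Let $\Phi_{s,t}H$ be the result of applying the gates in $(s,t]$. The evolution of a wedge is
$$W(x,s;y,t)=\big(\Phi_{s,t}|\cdot-x|\big)(y).$$
With $\sigma=\sqrt{\chi N/2}$ and $T=\sigma N/(2v)\asymp N^{3/2}$, define
$$\mathcal M_N(x,s;y,t)=\frac{v(t-s)T-W(\lfloor xN\rfloor,sT;\lfloor yN\rfloor,tT)}{\sigma},\qquad h^N_t(y)=\frac{vtT-\Phi_{0,tT}H(\lfloor yN\rfloor)}{\sigma}.$$

### 1.2 Results

Let $\mathcal L$ be the directed landscape [DOV]. The length $|\pi|$ of a continuous path $\pi$ on $[s,t]$ is the infimum of $\sum_i\mathcal L(\pi(t_i),t_i;\pi(t_{i+1}),t_{i+1})$ over partitions of $[s,t]$. For a closed interval $I$ set
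$$\mathcal L^I(x,s;y,t)=\sup\{|\pi|:\ \pi:[s,t]\to I,\ \pi(s)=x,\ \pi(t)=y\},\qquad \mathcal S=\mathcal L^{[0,1]}.$$
Write $(f\otimes F_{s,t})(y)=\sup_{x\in[0,1]}[f(x)+F(x,s;y,t)]$. We call the Markov process $t\mapsto f\otimes\mathcal S_{0,t}$ the *open KPZ fixed point* of the maximal current phase.

The following theorems hold for both models under (MC).

**Theorem 1 (scaling limit).** The function $\mathcal S$ is continuous. There is a coupling in which $\mathcal M_N\to\mathcal S$ in probability, uniformly on compact subsets of $\{x,y\in[0,1],\ s<t\}$. For any sequence of initial conditions independent of the gates, and any $0<t_0<t_1$,
$$\sup_{t\in[t_0,t_1]}\big\|h^N_t-h_0^N\otimes\mathcal S_{0,t}\big\|_\infty\to0\quad\text{in probability.}$$

Let $\nu$ be the law of $B+e$, where $B$ is a standard Brownian motion and $e$ is an independent standard Brownian excursion on $[0,1]$.

**Theorem 2 (stationarity).** Modulo additive constants, $\nu$ is the unique stationary law of the open KPZ fixed point. It is approached exponentially fast in total variation, uniformly in the initial condition. If $g\sim\nu$ is independent of $\mathcal S$, then $\mathbb E(g\otimes\mathcal S_{0,t})(0)=-3t/4$.

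The rescaled stationary height functions of both models converge to $\nu$. For the six-vertex stationary measure $(\tau_i)$ on a horizontal path, with $\rho=\sqrt r/(1+\sqrt r)$,
$$\sqrt{\tfrac{2}{\rho(1-\rho)N}}\ \sum_{i\le xN}(\tau_i-\rho)\ \Longrightarrow\ B(x)+e(x).$$

**Theorem 3 (mixing).** For every $\varepsilon\in(0,1)$, the total variation mixing time satisfies
$$c_\varepsilon N^{3/2}\le t_{\rm mix}(\varepsilon)\le C_\varepsilon N^{3/2}$$
for large $N$. There is no cutoff. (The six-vertex chain is observed at even times.)

**Theorem 4 (half-line).** On the half-line, with a left boundary satisfying its inequality in (MC), the rescaled wedge function converges in law to $\mathcal L^{[0,\infty)}$, uniformly on compact sets. In particular, the subcritical half-space directed landscape of [DZ] has the law of $\mathcal L^{[0,\infty)}$.

We do not treat the boundary of the phase, where equality holds in (MC).

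### 1.3 Previous work

On the line, Aggarwal, Corwin and Hegde proved that both models converge to the directed landscape and the KPZ fixed point [ACH1, ACH2]. Aggarwal, Corwin and Schmid treated ASEP on the circle [ACS].

With one boundary, Dauvergne and Zhang [DZ] constructed the half-space landscape as the limit of TASEP and exponential last passage percolation; see also [PNG]. They predicted the identity in Theorem 4. They also remarked that ASEP and the six-vertex model likely require significant new ideas.

With two boundaries, dynamical limits were known under weak asymmetry, where the limit is the open KPZ equation [CS, P]. At fixed asymmetry, the stationary measure of open ASEP was known to converge to $\nu$ [DEL, BW], and stationary laws had been proposed for a conjectural fixed point on an interval [BLD, BWW]. To our knowledge that process had not been constructed. Yang [Y] found the stationary measure and mean density of the six-vertex model on a strip, and left its fluctuations and scaling limits open.

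Gantert, Nestoridi and Schmid [GNS] conjectured Theorem 3 for open ASEP in the closed maximal current phase. The order $N^{3/2}$ was known for TASEP [S, SS] and at the triple point [FS]. Theorem 3 proves the conjecture in the whole interior of the phase.

### 1.4 Outline

No boundary rule can prevent the system from using paths in the interior. This gives $\mathcal M_N\ge\mathcal S-o(1)$ (Sections 4 and 5). For one special TASEP the reverse inequality is immediate, and this identifies the stationary law and growth rate of $\mathcal S$ (Section 6). The matrix ansatz shows that every model satisfying (MC) has the same growth rate. An exact eigenfunction then converts equality of growth rates into $\mathcal M_N\le \mathcal S+o(1)$ (Section 8). Section 7 proves exact coalescence, which yields uniqueness of the stationary law and the mixing bound.

The idea of saturating a one-sided inequality with stationary data, and then using full support, appears on the line in [ACH2]. The label processes of Section 4 follow a classical method; see [BS, DH].

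Constants $c,C$ do not depend on $N$. The symbols $o_P$ and $O_P$ refer to convergence and boundedness in probability. After Section 2, $\delta$ denotes a small time.

## 2. Quoted results and the current

Let $W^{\mathbb Z}$ and $\mathcal L_N$ be the analogues of $W$ and $\mathcal M_N$ on the line.

**(A) The landscape** [DOV, Sections 10–13; DV]. The function $\mathcal L$ is continuous, is superadditive under concatenation, and has independent time increments. Its law is invariant under translations, spatial reflection, time reversal and $1{:}2{:}3$ scaling. The variable $\mathcal L(0,0;0,1)$ has the GUE Tracy–Widom law. Almost surely all pairs of points are joined by geodesics.

For times in a bounded window, [DOV, Corollary 10.7 and Proposition 10.5] imply
$$\Big|\mathcal L(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\Xi\,(t-s)^{0.3}\log^2(2+|x|+|y|),\tag{2.1}$$
$$|\mathcal L(x,s;y,t)-\mathcal L(x',s;y',t)|\le\frac{\Xi'}{t-s}\big(|x-x'|+|y-y'|\big)^{0.4}\qquad(x,x',y,y'\in[0,1]).\tag{2.2}$$
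Here $\mathbb P(\Xi>m)\le Ce^{-cm}$, and $\Xi'<\infty$ almost surely.

**(B) Convergence on the line** [ACH1, Theorems 2.12 and 2.23]. For $u=(x,s;y,t)$ in a countable dense set there are $u_N\to u$ such that $\mathcal L_N(u_N)\to\mathcal L(u)$ jointly in law. (A six-vertex wedge is the quadrant model with step data. Allowing $u_N\neq u$ absorbs the different choice of time axis in [ACH1].)

By Skorokhod's theorem we fix a coupling in which this convergence is almost sure. Strips and half-lines use the bulk gates of the line. In the proofs, initial data are taken independent of the gates and of $\mathcal L$.

**(C) Tails** [ACG, Proposition B.1; DH, Section 1.3]. For $t\ge1$, $|y|\le ct$ and $m\ge0$,
$$\mathbb P\big(|W^{\mathbb Z}(0,0;y,t)-t\varphi(y/t)|\ge mt^{1/3}\big)\le Ce^{-cm},$$
where the limit shape satisfies $\varphi(z)=v+\chi z^2/(4v)+O(z^4)$.

**(D) Stationary TASEP** [DEL, BW]. For $q=\gamma=\delta=0$ and $\alpha=\beta=1$, the stationary profile $h^N_0-h_0^N(0)$ converges to $\nu$ in finite-dimensional distributions.

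Let $v_N$ be the mean growth of $H(0)$ per unit time in the stationary strip.

**Lemma 2.1.** Under (MC), $v_N=v\big(1+\frac3{2N}+o(\frac1N)\big)$. Equivalently, $(v-v_N)T/\sigma\to-3/4$.

*Proof.* Let $Z_N$ be the normalizing constant of the matrix ansatz. For ASEP,
$$v_N=2Z_{N-1}/Z_N,\qquad Z_N=(1-q)^{-N}\,\mathbb E(2+2Y)^N$$
by [DEHP, USW, BWe]. Here $Y$ has an Askey–Wilson law. Its four parameters are the roots of $\alpha z^2-(1-q-\alpha+\gamma)z-\gamma$ and of the same polynomial with $(\beta,\delta)$.

For the six-vertex model, the matrices in [Y, Theorems 2.8 and 2.9] satisfy $D^\to-D^\uparrow=I$ and $D^\to+E^\to=D^\uparrow+E^\uparrow$. So the mean flux through a left boundary gate is $Z_{N-1}/Z_N$, and this equals $v_N$. By [Y, Section 3.3],
$$Z_N=(1-r)^{-N}\,\mathbb E(1+r+2\sqrt r\,Y)^N.$$
The Askey–Wilson parameters are now the roots of $\mathsf a\sqrt r z^2-(1-r-\mathsf a+r\mathsf c)z-\mathsf c\sqrt r$ and of the same polynomial with $(\mathsf b,\mathsf d)$.

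Each of these quadratics is positive at $-1$, nonpositive at $0$, and positive at $1$ by (MC). All the parameters therefore lie in $(-1,1)$. So $Y$ has no atoms, and its density on $[-1,1]$ is $\sqrt{1-y^2}$ times a positive continuous function.

In both models it follows that $v_N/v=\mathbb EX^{N-1}/\mathbb EX^N$, where $X\in[0,1]$ has density asymptotic to $c\sqrt{1-x}$ at $1$. Laplace's method gives
$$\frac{v_N}{v}-1=\frac{\mathbb E[X^{N-1}(1-X)]}{\mathbb EX^N}\sim\frac{\Gamma(5/2)}{\Gamma(3/2)\,N}=\frac3{2N}.\qquad\square$$

## 3. The confined landscape

Length is additive under concatenation. Hence, for $s<s'<t$,
$$\mathcal S(x,s;y,t)=\sup_{z\in[0,1]}\big[\mathcal S(x,s;z,s')+\mathcal S(z,s';y,t)\big].\tag{3.1}$$

**Lemma 3.1.**

(a) Almost surely, in a bounded time window, for all sufficiently small $\delta=t-s$ and all $x,y\in[0,1]$,
$$-(1+3\delta^{0.05})\frac{(x-y)^2}\delta-C\delta^{0.2}\le\mathcal S(x,s;y,t)\le-\frac{(x-y)^2}{\delta}+\delta^{0.2}.$$
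Moreover, $\mathcal S(x,s;y,t)=\mathcal L(x,s;y,t)$ if $x,y\in[\delta^{0.63},1-\delta^{0.63}]$.

(b) $\mathcal S$ is almost surely continuous.

(c) Divide $[s,t]$ into $2^n$ equal steps. Let $\mathcal S_n(x,s;y,t)$ be the maximum of $\sum_i\mathcal L(z_i,t_i;z_{i+1},t_{i+1})$ over sequences in $[0,1]$ from $x$ to $y$. Then $\mathcal S_n\downarrow\mathcal S$.

(d) For fixed $u=(x,s;y,t)$ with $x,y\in(0,1)$, almost surely $\mathcal L^{[\varepsilon,1-\varepsilon]}(u)\uparrow\mathcal S(u)$ as $\varepsilon\downarrow0$.

*Proof.* (a) The upper bound follows from (2.1). Suppose a geodesic of duration $\delta$ passes at distance $D\le1$ from the straight segment between its endpoints. Then (2.1) gives $4D^2/\delta\le C\Xi\delta^{0.3}$. Thus $D<\delta^{0.63}$ for small $\delta$, which proves the last assertion.

For the lower bound, put $\delta_j=2^{-j}\delta^{1.05}$ for $j\ge0$. Let $x_j$ be the point of $[\delta_j^{0.6},1-\delta_j^{0.6}]$ nearest to $x$. The geodesic from $(x_{j+1},s+\delta_{j+1})$ to $(x_j,s+\delta_j)$ stays in $[0,1]$ and has length at least $-3\delta_j^{0.2}$. Concatenating these geodesics gives a path from $(x,s)$ to $(x_0,s+\delta_0)$. By continuity of $\mathcal L$, its length is at least $-C\delta^{0.2}$.

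Do the same backwards from $(y,t)$, and join $(x_0,s+\delta_0)$ to $(y_0,t-\delta_0)$ by a geodesic. This geodesic also stays in $[0,1]$. Since $|x_0-y_0|\le|x-y|$, the lower bound follows.

(b) By (a) and (3.1), $\mathcal S$ is bounded on compact sets. Fix $s'<t'$, and let $s\in(s'-\delta,s')$ and $t\in(t',t'+\delta)$. Split at $s'$ and $t'$ using (3.1). Only intermediate points with bounded parabolic terms can contribute, so
$$\mathcal S(x,s;y,t)=\sup_{z,z'}\Big[-\frac{(x-z)^2}{s'-s}+\mathcal S(z,s';z',t')-\frac{(z'-y)^2}{t-t'}\Big]+O(\delta^{0.05}).$$
The error is locally uniform, and the supremum is continuous in $(x,s;y,t)$. As $\delta$ is arbitrary, $\mathcal S$ has zero oscillation at every point.

(c) Superadditivity gives $\mathcal S_n\downarrow\mathcal S_\infty\ge\mathcal S$. Along a subsequence, the maximizers converge at all dyadic times to a function $\pi$. Every dyadic partition sum of $\pi$ is at least $\mathcal S_\infty$. Applied to a partition $\{s,s',t',t\}$, this and (2.1) show that $(\pi(s')-\pi(t'))^2/(t'-s')$ is bounded. So $\pi$ extends to a continuous path, and $|\pi|\ge\mathcal S_\infty$ by continuity of $\mathcal L$.

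(d) By scaling, $\mathcal L^{[\varepsilon,1-\varepsilon]}(u)$ has the law of $\sqrt{1-2\varepsilon}\,\mathcal S(u_\varepsilon)$, where $u_\varepsilon\to u$. By (b), its increasing limit has the law of $\mathcal S(u)$. That limit is at most $\mathcal S(u)$, so the two are equal. $\square$

## 4. Couplings

This section applies to the line, the half-line and the strip.

Gates preserve the order $\eta\le\eta'$. For ordered configurations the height difference is monotone in space, and no gate enlarges its range. Hence:

**(O)** If $H\le H'$ and their configurations are ordered, in either direction, then $\Phi H\le\Phi H'$.

For an interval $J$ of bonds, let $H^J$ agree with $H$ on $J$, with all sites to the left of $J$ filled and all sites to the right empty. Applying (O) to $H\le H^{(-\infty,z]}\le H(z)+|\cdot-z|$ gives
$$\Phi_{s,t}H(y)\le H(z)+W(z,s;y,t).\tag{4.1}$$
In particular, $W$ is subadditive and $\mathcal M_N$ is superadditive.

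**Lemma 4.1 (splitting).** Fix $H$, a bond $z$, and $\Phi=\Phi_{s,t}$. Put $H^-=H^{(-\infty,z]}$ and $H^+=H^{[z,\infty)}$. There is a random variable $Q\ge0$ with $\mathbb P(Q\ge k)\le Ce^{-ck}$ such that, at every bond,
$$0\le\min(\Phi H^-,\Phi H^+)-\Phi H\le 2Q .$$
Equality holds on the left wherever $|\Phi H^--\Phi H^+|\ge2Q$. The constants depend only on $q$, and $Q=0$ if $q=0$.

*Proof.* We have $\eta^-\le\eta\le\eta^+$. Call a site a *discrepancy* if $\eta^-\ne\eta^+$ there. We may assume that there are finitely many, since on the line we can replace $H$ by $H^{[-n,n]}$ and let $n\to\infty$.

Number the discrepancies from left to right, and label each by the value of $\eta$. A discrepancy removed by a boundary gate keeps its number and label, and is regarded as lying beyond that boundary. The initial word of labels is $0\cdots01\cdots1$.

The word changes only when a gate acts on two discrepancies. The marks of such a gate do not affect $\eta^\pm$. So, conditionally on the gate positions and the trajectories of $\eta^\pm$, the word undergoes a fixed sequence of independent adjacent updates. In each, $01\to10$ is $q$ times as likely as $10\to01$.

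Let $\mathrm{inv}$ count the pairs in which a $1$ precedes a $0$. Each update preserves the measure $q^{\rm inv}$, and this measure dominates the initial point mass. Hence every word has probability at most $q^{\rm inv}$ at time $t$. The number of words with $n$ inversions is at most the number of partitions of $n$, which is $e^{O(\sqrt n)}$. So $Q=\mathrm{inv}$ has the stated tail.

At a bond $y$ we have $\Phi H^\mp-\Phi H=2m_\mp$. Here $m_-$ counts the labels $1$ to the left of $y$, and $m_+$ counts the labels $0$ to its right. Since $m_-m_+\le Q$, either one of these counts vanishes or both lie in $[1,Q]$. $\square$

Apply the lemma repeatedly, bisecting an interval $J\subset[0,N]$. For an interval of length one, $H^J$ is a wedge. Together with (4.1), this gives an approximate variational formula. For fixed $H,J,s,t$, with probability at least $1-CNe^{-c\log^2N}$,
$$0\le\min_{x\in J}\big[H(x)+W(x,s;y,t)\big]-\Phi_{s,t}H^J(y)\le C\log^3N\quad\text{for all }y.\tag{4.2}$$
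For $q=0$ the difference is zero.

### Walls

To insert a *left wall* at a bulk bond $z$, keep only the sites to its right, and let every gate at $z$ fill site $z+1$. A *right wall* keeps the sites to the left of $z$, and its gates empty site $z$.

**Inserting a wall can only increase $W$.** Indeed, the configuration with a left wall dominates the original one, so the height difference is nonincreasing in space. At the right end this difference is nonnegative, because discrepancies can only leave there. Right walls are symmetric. Two walls can be inserted one after the other.

The next lemma says when walls have no effect. For $\tau\ge1$ put
$$\overline W(x,y)=W(x,0;y,\tau)-v\tau,\qquad V(y)=\sup_{0\le s\le t\le\tau}\big[W(y,s;y,t)-v(t-s)\big].$$
Consider the conditions
$$\begin{aligned}
&\text{(W1)}\quad \overline W(x,z)\ge2V(z)+k,\\
&\text{(W2)}\quad \overline W(z,y)\ge\overline W(x,y)+k,\\
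&\text{(W3)}\quad \overline W(z,x)\ge2V(x)+k+2.
\end{aligned}$$

**Lemma 4.2.** Fix $x$, $R\ge1$ and $k\ge20$. Outside an event of probability $CR\tau e^{-ck}$, the following hold for all $y$ in the retained region.

(i) If $|z-x|=R$ and (W1), (W2) hold, then a wall at $z$ does not change $W(x,0;y,\tau)$.

(ii) If (W1)–(W3) hold for both $z=x\pm R$, then the two walls together do not change $W(x,0;y,\tau)$.

*Proof.* Take $z=x-R$; the other side is symmetric. Let $\zeta$ and $\eta$ start from the wedges at $z$ and $x$. Let $\eta'$ start from the wedge at $x$ and have a wall at $z$. On the retained sites, $\zeta\le\eta\le\eta'$.

Number the discrepancies between $\zeta$ and $\eta'$ from right to left, including those removed at the right boundary. Call a discrepancy *good* if $\eta=1$ there, and *bad* otherwise. Initially all are good. The wall raises the height at $y$ by twice the number of bad discrepancies to the right of $y$. The number of good discrepancies to the right of $y$ is
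$$\tfrac12\big(R-D(y,t)\big),\qquad\text{where } D(y,t)=W(z,0;y,t)-W(x,0;y,t).$$

Let $m=\lfloor R/2\rfloor$. Condition on the gate positions and on the trajectories of $\zeta,\eta'$. Stop if the total number of discrepancies falls to $m$.

Define comparison labels on $\{1,\dots,m\}$ as follows. Initially they are independent, and label $i$ is bad with odds $q^{\,m-k/4-i}$. (For $q=0$, label $i$ is bad exactly when $i>m-k/4$.) Whenever a gate acts on discrepancies $i,i+1\le m$, update the comparison labels with the same marks. Their product law is reversible for each such update.

The expected number of these updates is at most $CR\tau$. By a union bound, outside an event of probability $CR\tau e^{-ck}$, comparison label $m$ is always bad and the comparison labels $i\le m-k/2+3$ are always good.

On this event, every bad true label in $\{1,\dots,m\}$ is also a bad comparison label. Common updates preserve this inclusion. All other gates, including those at the wall, affect only indices at least $m$. So the true labels $i\le m-k/2+3$ remain good.

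By subadditivity, for all $t\le\tau$,
$$-D(z,t)\ge\overline W(x,z)-2V(z),\qquad D(x,t)\ge\overline W(z,x)-2V(x).$$
Under (W1) there are always at least $(R+k)/2$ discrepancies, so we never stop. If $D(y,t)\ge k$, at most $m-k/2+1$ good discrepancies lie to the right of $y$. Then no bad one does. This proves (i).

Under (W3) we have $D(y,t)\ge k$ for all $y\ge x-1$ and all $t\le\tau$. So in case (ii), both one-wall processes agree with the original process at bonds $x-1,x,x+1$ at all times. Gluing them at $x$ therefore gives the two-wall process, and (ii) follows from (i). $\square$

## 5. The lower bound

Nothing in this section uses (MC).

**Lemma 5.1.** Suppose that $x\pm R$ are bulk bonds, $\tau\ge 1$, $R\le c\tau$ and $|y-x|\le R/4$. With probability at least $1-C\exp(-cR^2/\tau^{4/3})$,
$$W(x,0;y,\tau)\le W^{\mathbb Z}(x,0;y,\tau)\le v\tau+CR^2/\tau .$$

*Proof.* We first show that, on the line,
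$$\mathbb P\big(V(z)\ge Cm\tau^{1/3}\big)\le Ce^{-cm}\qquad(m\ge1).\tag{5.1}$$
Any subinterval of $[0,\tau]$ is a union of at most two dyadic intervals of each length $2^{-j}\tau\ge1$, and two end pieces of length at most $2$. By (C), outside an event of probability $Ce^{-cm}$, every dyadic interval of level $j$ contributes at most $(m+Cj)(2^{-j}\tau)^{1/3}$. The end pieces are bounded by counting gates. Subadditivity now gives (5.1).

We may assume that $R^2/\tau^{4/3}$ is large. By (C) and (5.1), conditions (W1)–(W3) hold on the line for $k=cR^2/\tau$, with the required probability. The error in Lemma 4.2 is of the same form. Hence $W^{\mathbb Z}(x,0;y,\tau)$ equals the value for the process with walls at $x\pm R$, which is at least $W(x,0;y,\tau)$. The second inequality is (C). $\square$

We now chain this estimate up to the boundary. Let $F_N$ be the rescaled wedge function of the strip, the half-line or the line. Put $\Delta_k=32^{-k}$ and $d_k=8^{-k}$. Let $k_N$ be the largest $k$ with $\Delta_kT\ge N^{0.45}$.

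**Lemma 5.2.** Fix a bounded time window, and let $2\le k\le k_N$. With probability at least $1-C\exp(-c2^{k/2})$,
$$F_N(x,s;y,t)\ge-C2^{-k}\Big(1+\frac{t-s}{\Delta_k}\Big)-CN^{-0.05}$$
for all $x,y\in[0,1]$ and $s\le t$ in the window such that either $x=y$ or $(t-s)/\Delta_k\ge|x-y|/d_k+20$.

Moreover, for each compact $\mathcal K\subset\{x,y\in[0,1],\ s<t\}$, the negative parts of $\inf_{\mathcal K}F_N$ are uniformly integrable.

*Proof.* A *$j$-node* is a point of $d_j\mathbb Z\times\Delta_j\mathbb Z$ whose space coordinate lies in $[5d_j,1-5d_j]$. A *$j$-step* joins two $j$-nodes, has duration $\Delta_j$, and has displacement at most $d_j$.

Apply Lemma 5.1 with $R=\lfloor4.5\,d_jN\rfloor$ and $\tau=\Delta_jT$. For $j\le k_N$,
$$R/\tau\le CN^{-0.08},\qquad R^2/\tau\asymp2^{-j}\sigma,\qquad R^2/\tau^{4/3}\asymp2^{2j/3}.$$
There are $O(256^j)$ steps of level $j$. So, with the stated probability, $F_N\ge-C2^{-j}$ on all $j$-steps with $k\le j\le k_N$. We may also assume that no bond has more than $CN^{0.45}$ gates in any period of length $20\Delta_{k_N}T$.

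Any point is joined to a $k_N$-node, within time $\Delta_{k_N}$ and distance $5d_{k_N}$, at cost at most $CN^{-0.05}$. Any $(j+1)$-node is joined to a $j$-node by at most $72$ steps of level $j+1$. Thus any point reaches a $k$-node within time $4\Delta_k$ and distance $6d_k$, at cost at most $C2^{-k}+CN^{-0.05}$. The same holds backwards in time.

If $(t-s)/\Delta_k\ge|x-y|/d_k+20$, the two resulting nodes can be joined by $k$-steps, and superadditivity gives the bound. If $x=y$ and $t-s<20\Delta_k$, use the first level $j$ with $20\Delta_j\le t-s$. If there is no such $j\le k_N$, use the bound on the number of gates.

In particular, $\mathbb P(\inf_{\mathcal K}F_N<-C16^k)\le C\exp(-c2^{k/2})$ for all large $k\le k_N$. Also $2^{k_N}\asymp N^{0.21}$, and counting gates bounds the second moment of $\inf_{\mathcal K}F_N$ by a power of $N$. Uniform integrability follows. $\square$

**Lemma 5.3 (pointwise implies uniform).** Let $F$ be a random continuous function. Suppose that for a dense set of $u$ there are $u_N\to u$ with $F_N(u_N)\ge F(u)-o_P(1)$. Then $F_N\ge F-o_P(1)$ uniformly on compact sets. The same holds for upper bounds.

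*Proof.* Fix a compact set and a large $k$. For each $u$ in the compact set we can choose $u^-$ and $u^+$ from one fixed finite subset of the dense set, as follows. Their space coordinates are within $d_k$ of those of $u$. Their time intervals are respectively shorter and longer than that of $u$, at both ends, by between $30\Delta_k$ and $40\Delta_k$.

On the event of Lemma 5.2, superadditivity gives
$$F_N(u_N^-)-C2^{-k}-o(1)\le F_N(u)\le F_N(u^+_N)+C2^{-k}+o(1).$$
Let $N\to\infty$ and then $k\to\infty$. $\square$

By (B), it follows that $\mathcal L_N\to\mathcal L$ in probability, uniformly on compact sets.

**Proposition 5.4.** For each compact $\mathcal K$, $\ \sup_{\mathcal K}(\mathcal S-\mathcal M_N)^+\to0$ in $L^1$.

*Proof.* Fix $u=(x,s;y,t)$ with $x,y\in(\varepsilon,1-\varepsilon)$. Divide $[s,t]$ into $n$ equal steps. Call a step *admissible* if its displacement is at most $\varepsilon/10$ and its endpoints lie in $\{x,y\}\cup(n^{-6}\mathbb Z\cap[\varepsilon,1-\varepsilon])$.

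Apply Lemma 5.1 with $R=\lfloor\varepsilon N/2\rfloor$. For large $N$, we have $\mathcal M_N\ge\mathcal L_N$ on all admissible steps, outside an event of probability $Cn^{13}\exp(-c\varepsilon^2n^{4/3})$. Off that event $\mathcal M_N(u)\ge A_n-o_P(1)$, where $A_n$ is the maximal sum of $\mathcal L$ along admissible steps from $(x,s)$ to $(y,t)$.

Take a continuous path $\pi$ in $[\varepsilon,1-\varepsilon]$ with these endpoints, and round its intermediate positions to the grid. For large $n$ the steps are admissible. By (2.2), rounding changes the sum by $O(n^2\cdot n^{-2.4})$. Hence $\liminf_nA_n\ge\mathcal L^{[\varepsilon,1-\varepsilon]}(u)$.

Lemma 3.1(d) now gives $\mathcal M_N(u)\ge\mathcal S(u)-o_P(1)$, and Lemma 5.3 makes this uniform. Uniform integrability follows from Lemma 5.2 and (2.1). $\square$

The choice of $[0,1]$ plays no role here or below. For a strip occupying $NI$, with $I$ a compact interval, the same proofs apply in the same coupling, with limit $\mathcal L^I$.

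## 6. A reference model

**Proposition 6.1.** For open TASEP with $\alpha=\beta=1$ and no reverse boundary rates, $\mathcal M_N\to\mathcal S$ in probability, uniformly on compact sets.

*Proof.* Realize this model as TASEP on the line with walls at $0$ and $N$. Then $\mathcal M_N\le\mathcal L_N$. Since $q=0$, formula (4.2) is exact. Splitting time into $2^n$ steps therefore gives $\mathcal M_N(u)\le\mathcal S_n(u)+o_P(1)$. Now apply Lemma 3.1(c), Lemma 5.3 and Proposition 5.4. $\square$

Walled systems on disjoint intervals use disjoint sets of gates. Passing to the limit, **the landscapes $\mathcal L^I$ for disjoint compact intervals $I$ are independent.**

For bounded $f$, and $g\sim\nu$, define
$$\Psi(f)=\mathbb E\sup_{x\in[0,1]}\,[f(x)+g(x)].$$

**Proposition 6.2.** The law $\nu$ is stationary modulo constants, and $\mathbb E(g\otimes\mathcal S_{0,t})(0)=-3t/4$. For every bounded $f$,
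$$\mathbb E\,\Psi(f\otimes\mathcal S_{0,t})=\Psi(f)-\tfrac34t.\tag{6.1}$$

*Proof.* Run the TASEP of Proposition 6.1 in stationarity, with $h_0^N(0)=0$. Then
$$h_t^N=h_0^N\otimes(\mathcal M_N)_{0,t}=h_0^N\otimes\mathcal S_{0,t}+o_P(1).$$
The modulus of continuity of $f\otimes\mathcal S_{0,t}$ is bounded by that of $\mathcal S$, whatever $f$ is. So the stationary profiles, linearly interpolated, are tight. By (D) they converge to $\nu$, and $\nu$ is stationary.

By stationarity and Lemma 2.1, the mean of $\sup h_t^N-\sup h_0^N$ tends to $-3t/4$. This variable lies between $\inf_{x,y}\mathcal M_N(x,0;y,t)$ and $\sup_{x,y}\mathcal L_N(x,0;y,t)$. The latter is at most
$$\mathcal L_N(0,-1;0,t+1)-\inf_x\mathcal L_N(0,-1;x,0)-\inf_y\mathcal L_N(y,t;0,t+1).$$
So (C) and Lemma 5.2 give uniform integrability, and
$$\mathbb E\big[\sup(g\otimes\mathcal S_{0,t})-\sup g\big]=-3t/4.$$
By stationarity of $\nu$, the left side equals $\mathbb E(g\otimes\mathcal S_{0,t})(0)$.

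By time reversal, $x\mapsto\sup_y[\mathcal S(x,0;y,t)+g(y)]$ is the sum of a $\nu$-distributed function and a random constant of mean $-3t/4$. Exchanging the two suprema in $\Psi(f\otimes\mathcal S_{0,t})$ gives (6.1). $\square$

**Lemma 6.3 (a spike).** For all $t,M>0$ and $\varepsilon\in(0,\frac12)$, with positive probability
$$\mathcal S(\tfrac12,0;y,t)\ge M+\mathcal S(x,0;y,t)\quad\text{for all $y$ and all $x$ with }|x-\tfrac12|\ge\varepsilon.$$

*Proof.* Choose $C_1$ so that, for every $\delta\le t/2$, the oscillation of $\mathcal S(\cdot,\delta;\cdot,t)$ is at most $C_1$ with probability at least $1/2$. Put $M'=M+C_1+1$. By (3.1) and independence in time, it suffices to find $\delta$ such that, with positive probability,
$$\mathcal S(\tfrac12,0;\tfrac12,\delta)\ge M'\qquad\text{and}\qquad\sup_{|x-1/2|\ge\varepsilon,\ y}\mathcal S(x,0;y,\delta)\le1.\tag{6.2}$$

Let $I=[\frac12-\frac\varepsilon4,\frac12+\frac\varepsilon4]$. By Lemma 3.1(a) and the Tracy–Widom law,
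$$\mathbb P\big(\mathcal L^I(\tfrac12,0;\tfrac12,s)\ge s^{1/3}\big)\ge c\quad\text{for all small }s.$$
Concatenate $n=\lceil M'^{3/2}\delta^{-1/2}\rceil$ such pieces, each of duration $\delta/n$. This shows that the event $A=\{\mathcal L^I(\frac12,0;\frac12,\delta)\ge M'\}$ has probability at least $e^{-C/\sqrt\delta}$.

Let $A'$ be the event that $\mathcal L^J(\cdot,0;\cdot,\delta)\le1$ for both $J=[0,\frac12-\frac\varepsilon2]$ and $J=[\frac12+\frac\varepsilon2,1]$. It is independent of $A$, and has probability at least $1/2$ for small $\delta$.

A path that starts at $x$ with $|x-\frac12|\ge\varepsilon$ and leaves these two intervals must move by $\varepsilon/2$. By (2.1), all such paths have length at most $1$, outside an event of probability $Ce^{-c/\delta}$.

So (6.2) has probability at least $\frac12e^{-C/\sqrt\delta}-Ce^{-c/\delta}$, which is positive for small $\delta$. $\square$

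## 7. Exact coalescence

Convergence of heights does not detect $o(\sqrt N)$ discrepancies. To remove all of them we use a two-species stationary measure on the line.

For ASEP put $\kappa_x=1$. For the six-vertex model put $\kappa_x=r^{-1/2}$ or $r^{1/2}$, according as site $x$ is the left or right input of its next gate. Let $\mu_p$ be the product measure with occupation odds $p\kappa_x$. It is stationary on the line, and its mean height speed is $v+O((p-1)^2)$.

Suppose that the configuration of $G$ has law $\mu_p$, with $p=1+O(N^{-1/2})$, and that $\tau\asymp T$. Then
$$\mathbb E\,\big|\Phi_{0,\tau}G(y)-G(y)-v\tau\big|=O(\sigma).\tag{7.1}$$
Indeed, the variable inside the absolute value has mean $O(\sigma)$. Its positive part has mean $O(\sigma)$ by (4.1) and Lemma 5.2.

**Lemma 7.1.** Let $\lambda>0$ and $p_\pm=e^{\pm\lambda/\sqrt N}$. There is a jointly stationary pair $\zeta^-\le\zeta^+$, with marginals $\mu_{p_-}$ and $\mu_{p_+}$, such that
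$$\limsup_{N\to\infty}\mathbb P\big(\zeta^-\ne\zeta^+\text{ somewhere in a given interval of $\varepsilon N$ sites}\big)\le C_\lambda\varepsilon^{1/4}.$$

*Proof.* We use Martin's queue [M]; its six-vertex version is due to [ANP].

Read the sites from right to left. At site $x$, an arrival occurs with odds $p_-\kappa_x$ and a service occurs independently with odds $p_+\kappa_x$. If both occur, there is a departure. A service alone, at queue length $k$, is unused with probability $q^k$ and otherwise causes a departure.

The queue length is reversible for the law $\varpi(k)\propto(p_-/p_+)^k/\prod_{i=1}^k(1-q^i)$. Run it in this law. Let $\zeta^-$ mark the departures and $\zeta^+$ the services. Reversibility exchanges arrivals and departures, so the marginals are as stated.

For ASEP, joint stationarity is proved in [M]. For the six-vertex model, define operators
$$\mathbf Ue_k=e_{k+1},\qquad \mathbf Ve_k=(1-q^k)e_{k-1},\qquad \mathbf Ke_k=q^ke_k.$$
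The probabilities of finite words are normalized matrix products of
$$X_0(\kappa)=1+p_-\kappa\mathbf U,\qquad X_1(\kappa)=p_+\kappa\mathbf K,\qquad X_2(\kappa)=p_+\kappa(p_-\kappa+\mathbf V),$$
where the index is $\zeta^-+\zeta^+$. We have $\mathbf{KU}=q\mathbf{UK}$, $\mathbf{VK}=q\mathbf{KV}$, $\mathbf{VU}=1-q\mathbf K$ and $\mathbf{UV}=1-\mathbf K$.

Expanding shows that $X_i(x)X_j(y)+X_j(x)X_i(y)$ is symmetric in $x,y$, and that for $i>j$
$$(x-qy)X_i(y)X_j(x)=(1-q)y\,X_i(x)X_j(y)+q(x-y)\,X_j(x)X_i(y).$$
When $y=rx$, the two coefficients on the right, divided by $x-qy$, are $1-\theta_2$ and $\theta_1$. So a gate simply exchanges the values of $\kappa$ at its two sites. This is stationarity.

It remains to bound the probability of an unused service. Put $m=\varepsilon^{1/4}\sqrt N$. Since $\varpi(k)\le C_\lambda/\sqrt N$, the queue starts below $2m$ with probability at most $C_\lambda\varepsilon^{1/4}$. Until the first unused service it follows a random walk with drift $O(\lambda/\sqrt N)$ per step. This walk moves by $m$ within $\varepsilon N$ steps with probability at most $C_\lambda\varepsilon^{1/2}$. An unused service above level $m$ has probability at most $Nq^m$. $\square$

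**Proposition 7.2.** Suppose that $\mathcal M_N\to\mathcal S$ in probability, uniformly on compact sets. Then for every $t>0$,
$$\liminf_{N\to\infty}\mathbb P\big(\text{all initial conditions give the same configuration at time }3tT\big)>0.$$

*Proof.* It suffices to couple the processes $\eta^0\le\eta^1$ started from the empty and full configurations. These are the wedges at $0$ and $N$. At any positive rescaled time, their heights therefore have oscillation $O_P(\sigma)$.

**Step 1: agreement on a window.** Let $z_\pm=\lfloor(\frac12\pm\frac1{50})N\rfloor$ and $\Lambda=[0.49N,0.51N]$. At time $tT$, start wedges at $z_\pm$. Call their configurations $\omega_\pm$ in the strip and $\omega_\pm^{\mathbb Z}$ on the line. At the same time, start the pair $\zeta^\pm$ of Lemma 7.1 on the line.

We claim that we can choose $\delta<t$, and then $\lambda$, so that the following holds for large $N$ with probability at least $3/4$. At time $(t+\delta)T$, on the sites inside $\Lambda$,
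$$\zeta^-\le\omega_-^{\mathbb Z}=\omega_-\le\eta^0\le\eta^1\le\omega_+=\omega_+^{\mathbb Z}\le\zeta^+.\tag{7.2}$$
We show that each of the three leftmost relations holds with probability close to one. The three rightmost relations are symmetric. Write $\Phi$ for the evolution over this period, whose length is $\tau=\delta T$.

*The relation $\omega_-\le\eta^0$.* Split the height $H$ of $\eta^0$ at time $tT$ at the bond $z_-$, as in Lemma 4.1. By Lemma 3.1(a), as $\delta\to0$, the value $\mathcal S(x,t;y,t+\delta)$ tends to $-\infty$ uniformly on $|x-y|\ge1/200$, and to $0$ on $x=y$.

So for small $\delta$, (4.1) and (4.2) give $\Phi H^-\ge\Phi H^++\sigma$ on $\Lambda$, with probability close to one. Lemma 4.1 then gives $\Phi H=\Phi H^+$ on $\Lambda$. The configuration of $H^+$ dominates the wedge at $z_-$, which proves the relation.

*The relation $\omega_-^{\mathbb Z}=\omega_-$.* Apply Lemma 4.2(ii) to both the line and the strip, with $x=z_-$, $R=\lfloor N/4\rfloor$ and $k=\sigma$. For small $\delta$, Lemma 5.2 gives $V\le\sigma$ with probability close to one. Conditions (W1)–(W3) for all $y\in\Lambda$ then follow from the convergence of $\mathcal L_N$ and $\mathcal M_N$, using (2.1) and Lemma 3.1(a). So on $\Lambda$ both processes equal the same two-wall process.

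*The relation $\zeta^-\le\omega_-^{\mathbb Z}$.* Now $\delta$ is fixed. Let $G$ be the initial height of $\zeta^-$, with $G(z_-)=0$, and split it at $z_-$. Let $y$ be the last bond of $\Lambda$. By (4.1), (C) and the central limit theorem,
$$\Phi G^-(y)\le G(z_--N)+W^{\mathbb Z}(z_--N,tT;y,tT+\tau)\le v\tau-c\lambda\sigma+O_P(\sigma).$$

Let $G_*$ be the height of a $\mu_1$-distributed configuration dominating $\zeta^-$, with $G_*(z_-)=0$. Then $G^+\ge G_*^+\ge G_*$, and each consecutive pair has ordered configurations. By (O) and (7.1),
$$\Phi G^+(y)\ge \Phi G_*(y)\ge v\tau-O_P(\sigma).$$

As $N\to\infty$, the bounds on both error terms are uniform in $\lambda$. For large $\lambda$ we therefore have $\Phi G^-\le\Phi G^+-\sigma$ at $y$, with probability close to one. The difference $\Phi G^--\Phi G^+$ is nondecreasing, so the same holds throughout $\Lambda$. By Lemma 4.1, $\Phi G=\Phi G^-$ on $\Lambda$. The configuration of $G^-$ is dominated by the wedge at $z_-$.

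This proves (7.2). By Lemma 7.1 there are $\varepsilon>0$ and $C_2$ such that, with probability at least $1/2$, the following hold at time $(t+\delta)T$:

- $\eta^0=\eta^1$ between the bonds $z_{1}=\lfloor(\frac12-\varepsilon)N\rfloor$ and $z_2=\lceil(\frac12+\varepsilon)N\rceil$;
- both heights have oscillation at most $C_2\sigma$.

**Step 2: the window takes over.** Now let $\Phi$ and $W(x;y)$ refer to the remaining period, up to time $3tT$. Its gates are independent of Step 1. Let $H$ be either of the two heights at its start, and put $z_0=\lfloor N/2\rfloor$.

Use Lemma 6.3 with $M=C_2+2$. With probability bounded below, for both choices of $H$,
$$H(x)+W(x;y)\ge H(z_0)+W(z_0;y)+\sigma\quad\text{for all $y$ and all }x\notin(z_1,z_2).$$
By (4.1) and (4.2), both $\Phi H^{[0,z_1]}$ and $\Phi H^{[z_2,N]}$ then exceed both $\Phi H^{[z_1,N]}$ and $\Phi H^{[z_1,z_2]}$ by at least $\sigma/2$, at every bond.

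Two applications of Lemma 4.1 give
$$\Phi H=\Phi H^{[z_1,N]}=\Phi H^{[z_1,z_2]},$$
outside an event of probability $o(1)$. The configuration of $H^{[z_1,z_2]}$ is the same for $\eta^0$ and $\eta^1$. So they have coalesced. $\square$

**Corollary 7.3.** For each $t>0$, $\nu$ is the only law invariant, modulo constants, under $f\mapsto f\otimes\mathcal S_{0,t}$. Convergence to $\nu$ is exponential in total variation, uniformly in $f$.

*Proof.* Apply Proposition 7.2 to the TASEP of Proposition 6.1. On the coalescence event, $\mathcal M_N(x,0;y,t)$ is a function of $x$ plus a function of $y$. This property is closed under uniform limits, so $\mathcal S(\cdot,0;\cdot,t)$ has it with some probability $p>0$. After a time block with this property, the profile modulo constants no longer depends on $f$. So the distance to $\nu$ at time $nt$ is at most $(1-p)^n$. $\square$

## 8. Proofs of Theorems 1–3

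### Proof of Theorem 1

Take either model under (MC). By Proposition 5.4, Lemma 5.3 and time translation, the convergence of $\mathcal M_N$ reduces to showing that, for each $t>0$,
$$\sup_{x,y}\big[\mathcal M_N(x,0;y,t)-\mathcal S(x,0;y,t)\big]\le o_P(1).\tag{8.1}$$
For the six-vertex model we round the microscopic times to even integers, as Lemma 5.3 allows.

Run the model in stationarity, with $h_0^N(0)=0$, and put $f_N=h_0^N\otimes\mathcal S_{0,t}$. By (4.1) and Proposition 5.4,
$$h_t^N\ge h_0^N\otimes(\mathcal M_N)_{0,t}\ge f_N-\epsilon_N,\qquad \epsilon_N\ge0,\quad\mathbb E\epsilon_N\to0.\tag{8.2}$$

**Step 1: the current leaves no room for an excess.** Stationarity and Lemma 2.1 give
$$\mathbb E\Psi(h_t^N)=\mathbb E\Psi(h_0^N)-\tfrac34t+o(1).$$
On the other hand, (6.1) gives
$$\mathbb E\Psi(f_N)=\mathbb E\Psi(h_0^N)-\tfrac34t.$$

Define $X_N(f)=\sup(h_t^N+f)-\sup(f_N+f)$, and let $g\sim\nu$ be independent of everything else. Then $\mathbb EX_N(g)\to0$ and $X_N(g)\ge-\epsilon_N$. Hence $X_N(g)\to0$ in probability.

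The functional $X_N$ is $2$-Lipschitz and is unchanged by adding constants. So for every continuous $f$ and every $\varepsilon>0$,
$$\mathbb P\big(X_N(f)>3\varepsilon\big)\cdot\nu\big(\|g-f+f(0)\|_\infty<\varepsilon\big)\le\mathbb P\big(X_N(g)>\varepsilon\big)\to0.$$
The second factor is positive, because Brownian motion has full support. Thus $X_N(f)\le o_P(1)$.

Take $f=-\lambda|\cdot-y_j|$, where $y_j$ runs over a finite $\lambda^{-2}$-net of $[0,1]$. This gives
$$\sup(h_t^N-f_N)\le w(\lambda)+2/\lambda+o_P(1),$$
where
$$w(\lambda)=\sup_{x,x',y,y'}\big[\mathcal S(x',0;y',t)-\mathcal S(x,0;y,t)-\lambda|x-x'|-\lambda|y-y'|\big].$$
By continuity of $\mathcal S$, $w(\lambda)\to0$ as $\lambda\to\infty$. Together with (8.2), we obtain
$$\big\|h_t^N-h_0^N\otimes\mathcal S_{0,t}\big\|_\infty=o_P(1).\tag{8.3}$$

**Step 2: the stationary law.** As in Proposition 6.2, (8.3) shows that the laws of $h_0^N$ are tight, and that every limit point is invariant under $\mathcal S_{0,t}$. By Corollary 7.3, $h_0^N\Rightarrow\nu$.

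**Step 3: all initial conditions.** Put
$$Y_N(f)=\sup\big[f\otimes(\mathcal M_N)_{0,t}-f\otimes\mathcal S_{0,t}\big].$$
This functional is also $2$-Lipschitz and unchanged by constants. By (8.2) and (8.3), $Y_N(h_0^N)\le o_P(1)$.

The profile $h_0^N$ is independent of $Y_N$. By Step 2, for each continuous $f$ it lies in any given ball around $f-f(0)$ with probability bounded below. As in Step 1, $Y_N(f)\le o_P(1)$.

Taking $f=-\lambda|\cdot-x_j|$ over a $\lambda^{-2}$-net bounds the left side of (8.1) by $w(\lambda)+2/\lambda+o_P(1)$. This proves (8.1), and so $\mathcal M_N\to\mathcal S$.

The statement for general initial conditions follows from (4.2), by a union bound over integer microscopic times. Between consecutive integer times, all heights change by at most $\log^2N$ with probability tending to one. $\square$

### Proof of Theorem 2

Proposition 6.2, Corollary 7.3 and Step 2 above give everything except the statement about horizontal paths.

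Let $H_t$ be the height of the stationary six-vertex model at microscopic time $t$, and let $t_0\sim T$ be even. Along the horizontal path starting at $(0,t_0)$,
$$H_{t_0+n}(n)-H_{t_0}(0)=n-2\sum_{i\le n}\tau_i.$$
Since $\rho=(1-v)/2$, this reads
$$\frac2\sigma\sum_{i\le n}(\tau_i-\rho)=h^N_{(t_0+n)/T}(n/N)-h^N_{t_0/T}(0).$$
The time shift is at most $N/T\to0$. The claim follows from the uniformity in time in Theorem 1 and from $\chi=4\rho(1-\rho)$. $\square$

### Proof of Theorem 3

Let $\mathrm{d}_N(t)$ be the worst-case total variation distance to stationarity at time $tT$. By Theorem 1 and Proposition 7.2, for every $t>0$ there is $p(t)>0$ such that, for large $N$ and all $n\ge1$,
$$\mathrm{d}_N(nt)\le(1-p(t))^n.$$
This gives the upper bound.

For the lower bound, consider the statistic $(H(N)-H(0))/\sigma$. It is tight in stationarity, by Theorem 2. Started from the empty configuration, its value at time $tT$ converges in law to
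$$\mathcal S(0,0;0,t)-\mathcal S(0,0;1,t).$$
By Lemma 3.1(a) this tends to infinity as $t\downarrow0$. Hence $\lim_{t\downarrow0}\liminf_N\mathrm{d}_N(t)=1$, which gives the lower bound.

Finally, choose $t$ so small that $\liminf_N\mathrm{d}_N(2t)>1/2$. For large $N$ we have $t_{\rm mix}(1/2)\ge2tT$, while $t_{\rm mix}(1-p(t)/2)\le tT$. So there is no cutoff. $\square$

## 9. Proof of Theorem 4

Compare the half-line with a strip of width $(K+1)N$. Give the strip the same left boundary gates, and any right boundary satisfying (MC). By Theorem 1 its rescaled wedge function converges to $\mathcal L^{[0,K+1]}$. By (2.1), on any compact set this limit equals $\mathcal L^{[0,\infty)}$ for all large $K$.

By Lemma 5.3, it is enough to prove the following for each fixed rescaled point: the half-line and strip values agree with probability tending to one, as $N\to\infty$ and then $K\to\infty$.

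Let $(x,0;y,\tau)$ be the corresponding microscopic point. Inserting a right wall at $z=KN$ turns both systems into the same system. By Lemma 4.2(i), it suffices to verify (W1) and (W2) for each of them, with $k=\sigma$.

By Lemma 5.2 and its translates, $V(z)/\sigma$ and $\overline W(x,y)/\sigma$ are bounded above in probability, uniformly in $K$. It remains to show that, in probability,
$$\overline W(x,z)/\sigma\to\infty\qquad\text{and}\qquad\overline W(z,y)/\sigma\to\infty.\tag{9.1}$$
For the strip this follows from Theorem 1 and (2.1).

For the half-line, take $p=e^{\pm1/\sqrt N}$. The measure $\mu_p$ is stationary on the half-line when the boundary flux equals the bulk flux. For $p=1$, this condition is equality in the left-boundary part of (MC). So for large $N$ we can make $\mu_p$ stationary by decreasing $\alpha$, or $\mathsf a$.

This change decreases $W$, by the argument used for walls. Let $\Phi'$ be the modified evolution, and let $G$ be a height function whose configuration has law $\mu_p$. The proof of (7.1) applies to $\Phi'$, uniformly in the position. By (4.1),
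$$\overline W(x,z)\ge\Phi'G(z)-G(x)-v\tau=G(z)-G(x)+O_P(\sigma).$$
For $p=e^{-1/\sqrt N}$, the right side is at least $(cK-O_P(\sqrt K))\sigma$. In the same way, $p=e^{1/\sqrt N}$ gives
$$\overline W(z,y)\ge G(y)-G(z)+O_P(\sigma)\ge(cK-O_P(\sqrt K))\sigma.$$
This proves (9.1), and with it the convergence.

By [DZ, Theorem 1.3], the wedge function of half-line TASEP with fixed $\alpha>1/2$ converges, under the same scaling, to the subcritical half-space directed landscape. That landscape therefore has the law of $\mathcal L^{[0,\infty)}$. $\square$
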